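\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}

\begin{document}
\title{Asymptotic equivalence and exact minimax bounds for a random diffusion coefficient under additive error measurements}
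\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A continuous martingale is observed at $n$ times with additive Gaussian errors, and the path of its diffusion coefficient $\sigma$ is to be inferred. When $\sigma$ is random, optimality is usually judged against the white noise model that describes the deterministic case. We determine the correct benchmark and show that it is a different one.

For arbitrary adapted $\sigma$ with H\"older exponent above $(1+\sqrt5)/4$, the problem is asymptotically equivalent to observing in white noise a signal $\sqrt{2\sigma}$ that may depend on the past of that noise. In this range, the optimal rate for goodness-of-fit tests and confidence balls at smoothness $s$ is $n^{-(4s-1)/(16s)}$, polynomially slower than the classical rate $n^{-s/(4s+1)}$. For $s\ge2$ this remains true when the errors are independent of the process. For every $s>0$ we also find the exact minimax constant of estimation. It solves an extremal problem in a Hardy space and is strictly larger than Pinsker's constant.
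\end{abstract}

\section{Introduction}
Suppose that we record
\begin{equation}\label{obs}
Z_j=X_{j/n}+\tau\eta_j,\qquad j=1,\dots,n,
\end{equation}
where the $\eta_j$ are standard Gaussian errors, $\tau>0$, and
\begin{equation}\label{price}
X_t=\int_0^t\sigma_u\,dW_u
\end{equation}
for a Brownian motion $W$. In finance $X$ is a latent price, the errors stand for market microstructure, and the object of interest is the path on $[0,1]$ of the diffusion coefficient, or volatility, $\sigma$.

This path is random and responds to the past of the price. It is not a parameter in the usual sense, and conditioning on it destroys the martingale property of $X$. Optimality is nevertheless assessed, as a rule, by proving an upper bound for random $\sigma$ and a lower bound for deterministic $\sigma$. This can succeed only if randomness makes the problem no harder. We show that it does make it harder, and we determine by how much.

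\subsection{Optimality for a random diffusion coefficient: some history}
\subsubsection*{Parameters and integrated volatility}
Gloter and Jacod \cite{GJ} proved local asymptotic normality at rate $n^{-1/4}$ for a deterministic $\sigma$ known up to a parameter. Multi-scale estimators \cite{Zhang}, realised kernels \cite{BHLS} and pre-averaging \cite{JLMPV} reach this rate for $\int_0^1\sigma_t^2dt$ with random $\sigma$. Rei\ss{} \cite{Reiss} found the efficient variance for deterministic $\sigma$, and Altmeyer and Bibinger \cite{AB} attained it under stochastic volatility. For this functional the deterministic submodel has been a reliable guide.

\subsubsection*{Inference on the whole path}
For deterministic $\sigma$ with H\"older exponent above $(1+\sqrt5)/4$, Rei\ss{} \cite{Reiss} showed that \eqref{obs} is asymptotically equivalent, in Le Cam's sense, to
\begin{equation}\label{wn}
dY_t=f_t\,dt+\eps\,dB_t,\qquad f=\sqrt{2\sigma},\qquad \eps=\tau^{1/2}n^{-1/4},
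\end{equation}
with $B$ a Brownian motion. The classical theory for signals with $s$ derivatives in $L^2$ then applies. The exact constant of estimation is Pinsker's \cite{Pinsker}, the optimal testing rate is Ingster's rate $\eps^{4s/(4s+1)}$ \cite{IS}, and confidence balls can adapt to any smoothness between $s$ and $2s$ \cite{CL,RV}.

Hoffmann, Munk and Schmidt-Hieber \cite{HMS} asked what optimality should mean for a random path. They proposed to count the loss only on the event that the path belongs to a given function class, and constructed an adaptive wavelet estimator that attains the rates of \eqref{wn} up to logarithms. Their lower bound comes from Rei\ss's theorem and so uses a volatility independent of $W$. The minimax theory for rough volatility in \cite{CHLRS} also assumes this independence. Kernel estimators \cite{FW} and goodness-of-fit tests \cite{VD,Bull} are available without it. We know of no extension of \eqref{wn} to a volatility that depends on the past in an unrestricted way, and of no exact constant or optimal $L^2$ testing rate for such a volatility.

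\subsection{Our results}
We use the criterion of \cite{HMS} and take the worst case over all adapted volatilities.
\begin{enumerate}
\item We extend Le Cam's deficiency to random parameters and show that \eqref{obs} is asymptotically equivalent to \eqref{wn}, where $f$ is now an arbitrary process \emph{adapted to a filtration for which $B$ is a Brownian motion} (Theorem \ref{thmA}). This contains the theorem of \cite{Reiss} and needs no more smoothness.
\item For every $s>0$ we find the exact minimax constant over a Sobolev class (Theorem \ref{thmB}). It exceeds Pinsker's constant. The range of $s$ includes the regularities of semimartingale and rough volatility.
\item The optimal testing rate is $\eps^{1-1/(4s)}$, against $\eps^{1-1/(4s+1)}$ in the deterministic case. Confidence balls adapt up to smoothness $2s-1/2$ and no further (Theorem \ref{thmC}).
\end{enumerate}
The reason for the difference is that an adapted signal can hide. If $f$ is a suitable Ornstein--Uhlenbeck process driven by $-B$, then $Y/\eps$ is again a Brownian motion. This is a noncanonical representation in the sense of L\'evy, see \cite{JY}. A smoother signal can hide only approximately, and the new rate measures how well.

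The blockwise spectral statistics that we use come from \cite{Reiss}, and the use of quantile couplings for equivalence from \cite{Nussbaum,GN}. Our least favourable signals are a causal filter of the noise plus an independent process. This is the form of the optimal input to a Gaussian channel with feedback \cite{CP}, and the duality in Lemma \ref{dual} is modelled on that theory \cite{Kim}. The confidence ball is built from an estimate of the loss, as in \cite{RV}.

Section \ref{main} states the results. Section \ref{constr} describes the procedures and reduces the theorems to four propositions, which are proved in Section \ref{proofs}.

\section{Main results}\label{main}
\subsection{The data generating model}
\begin{assumption}\label{ass}
On a filtered probability space, $W$ is an $(\cF_t)$-Brownian motion and $\sigma$ is positive, continuous and adapted. Each $\eta_j$ is standard normal, $\cF_{j/n}$-measurable and independent of $\cF_{j/n-}$.
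\end{assumption}

Throughout, $f=\sqrt{2\sigma}$, so that $\sigma^2=v(f)$ with $v(x)=x^4/4$, and $N=\eps^{-2}=\sqrt n/\tau$. We consider three sets of laws.
\begin{itemize}
\item $\cE_n$ consists of all laws of $(f,Z)$ under \eqref{obs}, \eqref{price} and Assumption \ref{ass}.
\item $\cE_n^{\rm ind}\subset\cE_n$ is obtained by requiring $(\eta_j)$ to be independent of $(\sigma,W)$.
\item $\cG_n$ consists of all laws of $(f,Y)$ under \eqref{wn}, where $f$ is continuous and adapted to a filtration for which $B$ is a Brownian motion.
\end{itemize}

\subsubsection*{Discussion of Assumption \ref{ass}}
Any form of leverage is allowed. In $\cE_n$ the volatility may also react to past errors, as it does whenever it is driven by observed prices, for instance in GARCH models. In $\cE_n^{\rm ind}$ it may not; this is the convention of \cite{HMS}. In other respects we keep the setting of \cite{Reiss}, which is narrower than that of \cite{HMS}: there is no drift, and the errors are Gaussian with known variance.

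\subsection{Statistical methodology}
\subsubsection*{Comparing models with a random parameter}
Let $P$ be a joint law of $f$ and some data, and let $K$ be a Markov kernel acting on the data alone. We write $KP$ for the joint law of $f$ and the transformed data.

\begin{definition}
The deficiency of a set of laws $\cE$ with respect to a set of laws $\cG$, over a function class $\cD$, is
\[
\delta_\cD(\cE,\cG)=\inf_K\ \sup_{P\in\cE}\ \inf_{Q\in\cG}\ \sup_{E\subset\{f\in\cD\}}\big(KP(E)-Q(E)\big).
\]
\end{definition}

Following \cite{HMS}, the risk of a possibly randomised decision $\hat d$ is $\E[w(\hat d,f)1_{\{f\in\cD\}}]$. If $0\le w\le1$, composition with $K$ shows that the minimax risk in $\cE$ exceeds that in $\cG$ by at most $\delta_\cD(\cE,\cG)$. The same bound holds over every subclass of $\cD$. For deterministic $f\in\cD$ we recover Le Cam's deficiency.

\subsubsection*{Function classes}
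Fix $R>1$ and $L>0$, and write $\|\cdot\|_2$ for the norm of $L^2([0,1])$. For $0<\alpha<1$ and $s>0$ let
\begin{align*}
\cH^\alpha&=\big\{f:[0,1]\to[1/R,R]:\ |f_t-f_u|\le R|t-u|^\alpha\big\},\\
\cW^s&=\Big\{f:\ \sum_{k\in\mathbb Z}|2\pi k|^{2s}|f[k]|^2\le L^2\Big\},\qquad f[k]=\int_0^1e^{-2\pi ikt}f_t\,dt.
\end{align*}
The Besov ball $\cB^s$, of type $B^s_{2,\infty}$, consists of the functions whose $L^2$ modulus of smoothness of order $\lfloor s\rfloor+1$ is at most $Lu^s$ at every step $u$.

On the line, put $\hat\phi(\omega)=\int\phi(t)e^{-i\omega t}dt$ and $\|a\|^2=(2\pi)^{-1}\int|a(\omega)|^2d\omega$. The Hardy space $\HH$ consists of the transforms of real functions in $L^2(0,\infty)$. Its elements are the transfer functions of causal filters. Finally, $z(\omega)=(i\omega)^s$, with the principal branch.

\subsection{The limit model and its error bounds}
\begin{theorem}\label{thmA}
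If $\alpha>(1+\sqrt5)/4$, then $\delta_{\cH^\alpha}(\cE_n,\cG_n)\to0$ and $\delta_{\cH^\alpha}(\cG_n,\cE_n)\to0$.
\end{theorem}

For smaller $\alpha$ the same kernels make an error of about $N^{e(\alpha)}$ in relative entropy, where
\[
e(\alpha)=\frac{1+2\alpha-4\alpha^2}{(2\alpha+1)^2}<\frac1{2\alpha+1}.
\]
This is still small enough to transfer exact constants. Define
\begin{equation}\label{kappa}
\kappa_s=\min\big\{\|a\|^2:\ a\in\HH,\ |z+\bar a|\ge1\text{ a.e.}\big\}
\end{equation}
and
\begin{equation}\label{const}
C_s=(2s+1)\,L^{2/(2s+1)}\Big(\frac{\kappa_s}{2s}\Big)^{2s/(2s+1)}.
\end{equation}

\begin{theorem}\label{thmB}
Let $s>0$ and $0<\alpha<\min(s,1)$, with $e(\alpha)<1/(2s+1)$. Then
\[
\lim_{n\to\infty}\ \inf_{\hat f}\ \sup_{P\in\cE_n}P\big[\|\hat f-f\|_2^2>x\,\eps^{4s/(2s+1)},\ f\in\cW^s\cap\cH^\alpha\big]=
\begin{cases}1,&x<C_s,\\0,&x>C_s.\end{cases}
\]
The constant $C_s$ is strictly larger than Pinsker's constant. Moreover $\kappa_1=4\sin^3\vartheta/(9\pi)$, where $\vartheta\in(0,\pi/2)$ solves $\tan\vartheta-\vartheta=\pi/2$.
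\end{theorem}

\begin{remark}
The condition on $e(\alpha)$ holds whenever $\alpha$ is close enough to $\min(s,1)$. Pinsker's constant is obtained by dropping the constraint $a\in\HH$ in \eqref{kappa}. This replaces $\kappa_s$ in \eqref{const} by
\[
\kappa_s^0=\|(1-|z|)_+\|^2=\frac{2s^2}{\pi(s+1)(2s+1)}.
\]
For $s=1$ the ratio of $C_s$ to Pinsker's constant is about $1.074$.
\end{remark}

For tests and confidence sets the rate itself changes. Put
\[
\rho_n=\eps^{1-1/(4s)}\asymp n^{-(4s-1)/(16s)},\qquad \cD_t=\cB^t\cap\cH^\alpha.
\]

\begin{theorem}\label{thmC}
Let $(1+\sqrt5)/4<\alpha<\min(s,1)$, and take all suprema over $P\in\cE_n$.

(i) The infimum over tests $\psi$ of
\[
\sup_PP[\psi=1,\ f\equiv1]+\sup_PP\big[\psi=0,\ f\in\cD_s,\ \|f-1\|_2\ge x_n\rho_n\big]
\]
tends to $0$ if $x_n\to\infty$ and to $1$ if $x_n\to0$.

(ii) For $0<\delta<1/2$ there is a ball, with centre $\hat f$ and radius $\hat\rho$, such that
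\begin{equation}\label{cover}
\limsup_n\sup_PP\big[\|\hat f-f\|_2>\hat\rho,\ f\in\cD_s\big]\le\delta
\end{equation}
and, for every $t\in[s,2s-1/2]$ and some $C=C(t,\delta)$,
\begin{equation}\label{size}
\limsup_n\sup_PP\big[\hat\rho>C\eps^{2t/(2t+1)},\ f\in\cD_s\cap\cD_t\big]\le\delta.
\end{equation}
No ball satisfying \eqref{cover} has $\hat\rho/\rho_n\to0$ in probability when $f\equiv1$.

(iii) If $s\ge2$, then (i) and (ii) also hold with $\cE_n^{\rm ind}$ in place of $\cE_n$.
\end{theorem}

Note that $\eps^{2t/(2t+1)}=\rho_n$ at $t=2s-1/2$. A confidence ball that is optimal for deterministic volatility has radius of order $\eps^{4s/(4s+1)}=o(\rho_n)$ at $f\equiv1$. It therefore cannot keep its coverage under stochastic volatility.

\begin{remark}
We do not claim that the threshold in Theorem \ref{thmA}, or the condition $s\ge2$ in Theorem \ref{thmC}(iii), is sharp. Over $\cE_n^{\rm ind}$, Theorem \ref{thmB} gives only an upper bound for the constant.
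\end{remark}

\section{Reduction to white noise and construction of the procedures}\label{constr}
From now on $n$ is large, and $\lesssim$ hides constants that depend neither on $n$ nor on the underlying law.

\subsection{Passing between prices and white noise}\label{kernels}
Let
\[
m=\big\lfloor N^{(4\alpha+1)/(2\alpha+1)^2}\big\rfloor,\quad h=1/m,\quad \ell=Nh,\quad u_*=N^{-1/(2\alpha+1)},\quad q=\lceil N^\iota\rceil,
\]
with $\iota>0$ so small that $qh/u_*\to0$ and $\ell(qh)^{2\alpha}\to0$. Then $\ell\to\infty$ and
\begin{equation}\label{orders}
Nh^{2\alpha}\asymp\frac m{Nu_*}\asymp N^{e(\alpha)},\qquad \frac h{u_*}\lesssim N^{e(\alpha)}.
\end{equation}
The $i$th white noise cell is $((i-1)h,ih]$. The $i$th price cell is $(t_{i-1},t_i]$, where $t_i=\lfloor nih\rfloor/n$, and it contains $k=nh+O(1)$ observations. We attach two vectors to it.
\begin{itemize}
\item The \emph{inner vector} consists of the $k-1$ differences of consecutive observations in the cell, multiplied by $\sqrt n$ and written in the orthonormal discrete sine basis.
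\item The \emph{outer vector} is formed in the same way from the sequence made of $X_{t_{i-1}}$, the first $k-1$ observations and $X_{t_i}$. It has $k$ entries and is written in the discrete cosine basis.
\end{itemize}
Up to the factor $n\tau^2$, the differenced errors have as covariance the discrete Dirichlet and Neumann Laplacian respectively, which these bases diagonalise. Hence, if $f$ equals a constant $x$ on the cell, the two vectors have law
\[
\sN_x=\bigotimes_{r\in\Lambda}\cN\big(0,v(x)+\lambda_r\big),\qquad \lambda_r=4n\tau^2\sin^2\frac{\pi r}{2k},
\]
with $\Lambda=\{1,\dots,k-1\}$ and $\Lambda=\{0,\dots,k-1\}$ respectively. For any nonempty $\Lambda\subset\{0,\dots,k-1\}$, the score at $x_0$ and its variance are
\[
S(y)=\frac{v'(x_0)}2\sum_{r\in\Lambda}c_r(c_ry_r^2-1),\qquad \ell_\Lambda=\frac{v'(x_0)^2}2\sum_{r\in\Lambda}c_r^2,\qquad c_r=\frac1{v(x_0)+\lambda_r}.
\]
Let $G_{x_0}(y)$ be the increasing function of $S(y)$ that is standard normal under $\sN_{x_0}$.

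Both kernels build output cell $i$ from input cell $i+q$. Because of this lag, the path of $f$ on an output cell is already determined when the noise for that cell is produced. Let $s_i$ be the right end of input cell $i+q$, with $s_i=1$ for $i\ge m-q$. Let $\tilde x_i$ be the pilot estimator of $f_{s_{i-1}}$ given by Lemma \ref{pilot}. It uses only the input up to time $s_{i-1}$.

\emph{The kernel $K$, from prices to white noise.} Let $g_i=G_{\tilde x_i}(y)$, where $y$ is the inner vector of price cell $i+q$. Give $Y$ the increment $h\tilde x_i+\eps\sqrt h\,g_i$ over cell $i$, and interpolate with $\eps$ times an independent Brownian bridge.

\emph{The kernel $K'$, from white noise to prices.} Let $g_i=\sqrt\ell\,\big((Y_{s_i}-Y_{s_{i-1}})/h-\tilde x_i\big)$. Draw the outer vector of price cell $i$ from $\sN_{\tilde x_i}$ conditioned on $G_{\tilde x_i}=g_i$. These vectors determine values for the $X_{t_i}$ and for all observations but the last of each cell. The last one is obtained by adding an independent error to $X_{t_i}$.

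For $i>m-q$ no input cell is left, and both kernels take for $g_i$ an independent standard normal variable.

\subsection{The linear estimator}
Given a continuous $a\in\HH$, put $D=z+\bar a$ and $b=(\kappa_s\eps^2/(2sL^2))^{1/(2s+1)}$. Define $\hat f$ by
\begin{equation}\label{est}
\hat f[k]=\Gamma(2\pi kb)\int_0^1e^{-2\pi ikt}dY_t,\qquad \Gamma=1-\frac{z\bar D}{\max(1,|D|^2)}.
\end{equation}
We shall take $a$ close to a minimiser in \eqref{kappa}. The minimiser without the constraint $a\in\HH$ would give Pinsker's filter $\Gamma=(1-|z|)_+$.

\subsection{The confidence ball}\label{ball}
Let $M\asymp\eps^{-1/s}$ be a power of $4$, so that $\rho_n^2\asymp\eps^2\sqrt M$, and let $r=\lfloor2s\rfloor+1$. Cut $[0,1]$ into $M$ equal intervals. On each of them, identify polynomials of degree less than $r$ with $\R^r$ through the orthonormal Legendre basis. Let $y_i\in\R^r$ be the projection of $dY$ on interval $i$, and let $T$ be the fixed matrix that continues a polynomial to the next interval.

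For dyadic $b\in[1/M,1/\sqrt M]$ define $\hat f_b$ as follows. On the first $i_0=2\sqrt M$ intervals it equals $y_i$. Elsewhere, cut $[0,1]$ into blocks of length $b$, and on block $j$ use the continuation of the polynomial projection of $dY$ on block $j-2$. Let $\hat p_i^{\,b}$ be the restriction of $\hat f_b$ to interval $i$, and put
\[
\hat\Delta_b=\sum_{i>i_0}\big\langle Ty_{i-1}-\hat p_i^{\,b},\ y_i-\hat p_i^{\,b}\big\rangle .
\]
With $\hat b$ minimising $\hat\Delta_b$, the centre is $\hat f_{\hat b}$ and $\hat\rho^2=2(\hat\Delta_{\hat b})_++C_0\rho_n^2$.

\subsection{Error bounds}
\begin{proposition}[Comparison]\label{P1}
Let $0<\alpha<1$ and $e>e(\alpha)$, and let $\iota$ be small enough.

(i) If $e<0$, both deficiencies in Theorem \ref{thmA} tend to $0$.

(ii) For every $P\in\cE_n$ there is $Q\in\cG_n$ such that, for all $E\subset\{f\in\cH^\alpha\}$,
\[
KP(E)\le\frac{N^e+1}{\log(1/Q(E))}+O(N^{-1}).
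\]

(iii) Use $\tilde x_i=1$ in $K'$. Suppose that $Q\in\cG_n$ satisfies
\begin{equation}\label{local}
f\in\cH^\alpha\quad\text{and}\quad\|f-1\|_\infty\le N^{-\alpha/(2\alpha+1)}\quad\text{almost surely}.
\end{equation}
Then there is $P\in\cE_n$, with $f\in\cH^\alpha$ almost surely, such that $P(E)\le(N^e+1)/\log(1/K'Q(E))$ for all $E$.
\end{proposition}

\begin{proposition}[Exact constant]\label{P2}
Let $s>0$.

(i) For $x>C_s$ there are $a\in\HH$ and $c>0$ such that the estimator \eqref{est} satisfies, for all $Q\in\cG_n$,
\[
Q\big[\|\hat f-f\|_2^2>x\eps^{4s/(2s+1)},\ f\in\cW^s\big]\le\exp(-cN^{1/(2s+1)}).
\]

(ii) For $x<C_s$ and $\alpha<\min(s,1)$ there are $c>0$ and $Q\in\cG_n$ satisfying \eqref{local} such that, for every randomised estimator,
\[
Q\big[\|\hat f-f\|_2^2\le x\eps^{4s/(2s+1)}\ \text{ or }\ f\notin\cW^s\big]\le\exp(-cN^{1/(2s+1)}).
\]
\end{proposition}

\begin{proposition}[Confidence ball]\label{P3}
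Let $s>1/2$. For large $C_0$, the ball of Section \ref{ball} satisfies \eqref{cover} and \eqref{size} with suprema over $\cG_n$.
\end{proposition}

\begin{proposition}[Hidden signals]\label{P4}
Let $s>\max(\alpha,1/2)$. There is $C$ such that, for every small $\theta>0$, some law in $\cG_n$ has the following two properties.
\begin{itemize}
\item The law of the data is within $C\theta+o(1)$, in total variation, of their law for $f\equiv1$.
\item With probability at least $1-C\theta-o(1)$, we have $f\in\cD_s$ and $\|f-1\|_2^2\ge\theta\rho_n^2/C$.
\end{itemize}
If $s\ge2$, some law in $\cE_n^{\rm ind}$ has the same properties.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}]
We have $e(\alpha)<0$ exactly when $\alpha>(1+\sqrt5)/4$, so Theorem \ref{thmA} is Proposition \ref{P1}(i).

For Theorem \ref{thmB}, choose $e(\alpha)<e<1/(2s+1)$. The case $x>C_s$ follows from Propositions \ref{P1}(ii) and \ref{P2}(i). For $x<C_s$, apply Proposition \ref{P2}(ii) to a given estimator composed with $K'$, and then use Proposition \ref{P1}(iii). The statements about the constant are in Lemmas \ref{dual} and \ref{sone}.

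In Theorem \ref{thmC}, the bounds \eqref{cover} and \eqref{size} follow from Proposition \ref{P3} and Theorem \ref{thmA}. Consider the test that rejects when $\|\hat f-1\|_2>\hat\rho$ or $\hat\rho>x_n\rho_n/3$. If $x_n\to\infty$, its total error is at most $3\delta+o(1)$, by \eqref{cover} and by \eqref{size} with $t=2s-1/2$. Here $\delta$ is arbitrary. These upper bounds hold a fortiori over $\cE_n^{\rm ind}$.

If $x_n\to0$, Proposition \ref{P4} shows that every test in $\cG_n$ has total error at least $1-2C\theta-o(1)$, for every small $\theta$. This passes to $\cE_n$ by Theorem \ref{thmA}, and for $s\ge2$ it holds directly in $\cE_n^{\rm ind}$. Finally, suppose that a ball satisfies \eqref{cover} and has $\hat\rho/\rho_n\to0$ at $f\equiv1$. Then the test above has total error at most $2\delta+o(1)$ for some $x_n\to0$, a contradiction.
\end{proof}

\section{Proofs}\label{proofs}
\subsection{Proof of Proposition \ref{P1}}
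\subsubsection*{Preliminaries: information inequalities}
The variational formula for relative entropy, applied to $\log(dP_2/dP_3)$, gives
\begin{equation}\label{tri}
\KL(P_1\|P_3)\le2\,\KL(P_1\|P_2)+\chi^2(P_2\|P_3).
\end{equation}
If $\Sigma\ge cI$ and $\|\Xi\|_{\rm op}\le c/2$, then
\begin{equation}\label{gauss}
\KL\big(\cN(0,\Sigma+\Xi)\|\cN(0,\Sigma)\big)\le\|\Sigma^{-1/2}\Xi\Sigma^{-1/2}\|_{\rm HS}^2\le\|\Xi\|_{\rm op}^2\operatorname{tr}\Sigma^{-2}.
\end{equation}

\begin{lemma}[Replacement]\label{replace}
Let $\sP$ and $\sQ$ be laws of a sequence $U_0,A_1,U_1,\dots,A_m,U_m$ with values in Polish spaces. Suppose they are generated by the same successive conditional laws, except for the conditional laws $\sP_i$ and $\sQ_i$ of $A_i$. Let $\Omega_i$ be an event, determined by the predecessors of $A_i$, on which $\KL(\sP_i\|\sQ_i)\le d_i$. Put $\Omega_*=\bigcap_i\Omega_i$ and $d=\sum_id_i$. Then
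\[
\|\sP-\sQ\|_{\rm TV}\le\sqrt{2d}+\min\{\sP(\Omega_*^c),\sQ(\Omega_*^c)\},\qquad
\sP(E)\le\frac{d+1}{\log(1/\sQ(E))}+\sP(\Omega_*^c),
\]
and $\sQ(\Omega_*)=1$ implies $\sP(\Omega_*)=1$.
\end{lemma}
\begin{proof}
Let $\sP'$ use $\sP_i$ on $\Omega_i$ and $\sQ_i$ elsewhere. It agrees with $\sP$ on $\Omega_*$, so $\sP'(\Omega_*^c)=\sP(\Omega_*^c)$. By the chain rule $\KL(\sP'\|\sQ)\le d$. Hence $\sP'\ll\sQ$, $\|\sP'-\sQ\|_{\rm TV}\le\sqrt{d/2}$, and $\sP'(E)\log(1/\sQ(E))\le d+\log2$.
\end{proof}

\subsubsection*{Preliminaries: estimates on one cell}
The first lemma is valid for any cell length $h\le1$ with $\ell=Nh\to\infty$.

\begin{lemma}[Gaussian approximation]\label{cell}
Let $x,x_0\in[1/R,R]$ with $|x-x_0|\le\ell^{-1/2}$. Put $G=G_{x_0}$, $\mu=\sqrt{\ell_\Lambda}(x-x_0)$ and $\tilde\sN_x=e^{\mu G-\mu^2/2}\,\sN_{x_0}$. Then, with norms taken under $\sN_{x_0}$,
\[
\|S-\sqrt{\ell_\Lambda}G\|_{L^4}\lesssim1,\qquad \|d\sN_x/d\sN_{x_0}\|_{L^8}\lesssim1,\qquad \chi^2(\sN_x\|\tilde\sN_x)\lesssim(x-x_0)^2.
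\]
If $\Lambda\supset\{1,\dots,k-1\}$, then $\ell_\Lambda=\ell+O(1)$, and we may take $\mu=\sqrt\ell(x-x_0)$ instead.
\end{lemma}

Under $\tilde\sN_x$ the statistic $G$ is exactly $\cN(\mu,1)$, and the law of $y$ given $G$ is the same as under $\sN_{x_0}$.

\begin{proof}
Write $v_0=v(x_0)$ and $A=4n\tau^2$. Since $c_r$ is monotone in $r$,
\begin{align*}
\sum_{r=1}^{k-1}c_r^2&=\frac{2k}\pi\int_0^{\pi/2}\frac{d\phi}{(v_0+A\sin^2\phi)^2}+O(1)\\
&=\frac{k(2v_0+A)}{2(v_0(v_0+A))^{3/2}}+O(1)=\frac\ell{4v_0^{3/2}}+O(1).
\end{align*}
As $v'(x_0)^2=8v_0^{3/2}$, this gives the formula for $\ell_\Lambda$. It also gives $\ell_\Lambda\lesssim\ell$ for every $\Lambda$.

We use the following theorem of Bobkov \cite{Bobkov}, in the case $p=4$. If $\xi_r$ are independent and centred with $\sum\E\xi_r^2=1$, then the Wasserstein distance of order $p$ between the law of $\sum\xi_r$ and $\cN(0,1)$ is at most $C_p(\sum\E|\xi_r|^{p+2})^{1/p}$. The quantile coupling attains this distance, so
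\[
\E|S-\sqrt{\ell_\Lambda}G|^4\lesssim\sum c_r^6\Big/\sum c_r^2\lesssim1.
\]

Let $\delta=v(x)-v_0$ and $\zeta_r^2=c_ry_r^2$. The log-likelihood ratio of $\sN_x$ to $\sN_{x_0}$ is
\[
L_1=\frac12\sum_r\frac{\delta c_r}{1+\delta c_r}(\zeta_r^2-1)+\frac12\sum_r\Big(\frac{\delta c_r}{1+\delta c_r}-\log(1+\delta c_r)\Big).
\]
Since $\ell\delta^2\lesssim1$ and $\delta\to0$, we have $\E e^{8L_1}\lesssim1$. By Taylor expansion, $L_1$ differs in $L^4$ from $(x-x_0)S-(x-x_0)^2\ell_\Lambda/2$ by $O(\sqrt\ell\delta^2+\ell|\delta|^3)=O(|\delta|)$. So $L_2=\mu G-\mu^2/2$ satisfies $\|L_1-L_2\|_{L^4}\lesssim|x-x_0|$, for either choice of $\mu$. By Cauchy--Schwarz,
\[
\chi^2(\sN_x\|\tilde\sN_x)\le\E\big[(L_1-L_2)^2(e^{2L_1-L_2}+e^{L_2})\big]\lesssim(x-x_0)^2.\qedhere
\]
\end{proof}

The next lemma replaces the comparison of covariance operators in \cite{Reiss}, which is not available because the data are not Gaussian.

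\begin{lemma}[Freezing the volatility]\label{freeze}
Work under Assumption \ref{ass} with $f\in\cH^\alpha$ almost surely. Consider a price cell starting at $t$. Let $\mathsf L$ be the conditional law of its inner vector given a sub-$\sigma$-field of $\cF_t$ that determines $f_t$. Then $\KL(\mathsf L\|\sN_{f_t})\lesssim\ell h^{2\alpha}$ almost surely.
\end{lemma}
\begin{proof}
By convexity we may condition on $\cF_t$. For $u\ge t$ put
\[
V_u=\int_t^ue^{-\sqrt n(u-w)}(\sigma_w-\sigma_t)\,dW_w.
\]
On the cell, $\E V_u^2\lesssim h^{2\alpha}/\sqrt n$. Define
\[
\tilde W_u=W_u-W_t+\frac{\sqrt n}{\sigma_t}\int_t^uV_w\,dw,\qquad \tilde\eta_j=\eta_j+V_{j/n}/\tau.
\]
Since $dV=-\sqrt nV\,du+(\sigma-\sigma_t)dW$, we have $Z_j=X_t+\sigma_t\tilde W_{j/n}+\tau\tilde\eta_j$. Both shifts are predictable. By Girsanov's theorem, the entropy of $(\tilde W,\tilde\eta)$ relative to a Brownian motion with independent standard normal errors is at most
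\[
\frac12\E\Big[\frac n{\sigma_t^2}\int V_u^2\,du+\frac1{\tau^2}\sum_jV_{j/n}^2\Big]\lesssim\sqrt n\,h^{1+2\alpha},
\]
where the integral and the sum run over the cell. (Apply the theorem with $V$ truncated, and then use lower semicontinuity of the entropy.)
\end{proof}

\begin{lemma}[Pilot estimators]\label{pilot}
Let $u_i=\min\{(i+q-1)h,u_*\}$ and $\gamma_i^2=q/(Nu_i)$. In each of the two models there are estimators $\tilde x_i\in[1/R,R]$, based on the data up to time $s_{i-1}$, with the following property. If $f\in\cH^\alpha$ almost surely, then $|\tilde x_i-f_{s_{i-1}}|\le\gamma_i$ for all $i\le m$, with probability $1-O(N^{-1})$.
\end{lemma}
\begin{proof}
Write $t=s_{i-1}$ and $u=u_i$, and note that $u^\alpha\le(Nu)^{-1/2}$. By Markov's inequality and a union bound, it suffices to obtain an error of order $u^\alpha+(Nu)^{-1/2}$ in every $L^p$. In white noise, average $dY$ over $[t-u/2,t]$ and truncate to $[1/R,R]$.

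For prices we pre-average, as in \cite{JLMPV,HMS}. Let $k'=\lceil\sqrt n\rceil$ and cut the same window into groups of $2k'$ observations. Their number is of order $Nu$. In a group, let $\bar Z$ be the mean of the second half minus the mean of the first half. Then
\[
\bar Z=\int\phi\sigma\,dW+\frac\tau{k'}\sum_j\pm\eta_j,
\]
with $\phi$ deterministic and $\int\phi^2\asymp n^{-1/2}$. The two martingales are orthogonal. Hence the variables
\[
\frac{\bar Z^2-2\tau^2/k'}{\int\phi^2}-\frac{\int\phi^2\sigma^2}{\int\phi^2}
\]
are martingale differences along the groups, with bounded moments of all orders. By Burkholder's inequality, the average of the first ratio estimates $\sigma_t^2$ with the required accuracy. Truncate it and apply $v^{-1}$.
\end{proof}

\subsubsection*{Completion of proof of Proposition \ref{P1}}
We may assume that $f\in\cH^\alpha$ almost surely in the input model. Indeed, keep $f$ constant from the last time up to which it satisfies the constraints defining $\cH^\alpha$, or replace it by $1$ if $f_0\notin[1/R,R]$, and use the same noise. The new process is adapted, and nothing changes on $\{f\in\cH^\alpha\}$. So the probability of an event $E\subset\{f\in\cH^\alpha\}$ can only increase.

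Let $U_i$ consist of $f$ and the input data on $[0,s_i]$, and let $A_i$ be the output on cell $i$. Put $x_i=f_{s_{i-1}}$ and $\Omega_i=\{|\tilde x_i-x_i|\le\gamma_i\}$, and note that $\gamma_i\le\ell^{-1/2}$. The path of $f$ on output cell $i$ is determined by $U_{i-1}$ and is within $C(qh)^\alpha$ of $x_i$.

Applying the kernel to the input model gives a first law for $(U_0,A_1,U_1,\dots)$, the \emph{transformed law}. We define a second one, the \emph{exact law}, as follows.
\begin{itemize}
\item Draw $A_i$ from the output model, with fresh noise and with the path of $f$ prescribed by $U_{i-1}$.
\item Draw $U_i$ from the same conditional law as under the transformed law. On null sets of histories, let it continue $f$ as a constant.
\end{itemize}
Under the exact law, $f$ and the output have a law in $\cG_n$ in the case of $K$, and in $\cE_n$ in the case of $K'$. To see this, let the filtration reveal $U_{i-1}$ at the start of output cell $i$, and the fresh noise as it unfolds. Then $f$ is adapted and the noise has the required independence from the past.

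In both directions, $\sQ$ will denote the law with white noise in the role of the given model or of the exact output, and $\sP$ the other one. That is, for $K$ we let $\sP$ be the transformed law and $\sQ$ the exact law, and for $K'$ we let $\sP$ be the exact law and $\sQ$ the transformed law. We claim that on $\Omega_i$, after discarding a null set of histories,
\begin{equation}\label{di}
\KL(\sP_i\|\sQ_i)\lesssim\ell(qh)^{2\alpha}+\gamma_i^2+\ell\gamma_i^2\,1_{\{i>m-q\}}.
\end{equation}
We use Lemma \ref{cell} with $x_0=\tilde x_i$, $x=x_i$ and $\mu=\sqrt\ell(x_i-\tilde x_i)$.

\emph{The kernel $K$.} For $i\le m-q$, Lemmas \ref{cell} and \ref{freeze} and \eqref{tri} show that the conditional law of $g_i$ has entropy $O(\ell h^{2\alpha}+\gamma_i^2)$ relative to $\cN(\mu,1)$. For $i>m-q$ this entropy is $\mu^2/2\le\ell\gamma_i^2$. If $g_i$ were exactly $\cN(\mu,1)$, the output would be $\eps$ times a Brownian motion plus the constant drift $x_i$. The $\chi^2$-divergence of that law from $\sQ_i$ is
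\[
\exp\Big(N\int(f-x_i)^2\Big)-1\lesssim\ell(qh)^{2\alpha},
\]
with the integral over the output cell. A second use of \eqref{tri} gives \eqref{di}.

\emph{The kernel $K'$.} Here $A_i$ is the outer vector. The law $\sP_i$ is Gaussian, and its covariance differs from that of $\sN_{x_i}$ by $O((qh)^\alpha)$ in operator norm. By \eqref{gauss}, \eqref{tri} and Lemma \ref{cell},
\[
\KL(\sP_i\|\tilde\sN_{x_i})\lesssim\ell(qh)^{2\alpha}+\gamma_i^2.
\]
The laws $\tilde\sN_{x_i}$ and $\sQ_i$ are the images, under one and the same kernel, of $\cN(\mu,1)$ and of the conditional law $\nu$ of $g_i$. For $i\le m-q$, a Girsanov change of measure removing the drift $f-x_i$ on the input cell turns $\nu$ into $\cN(\mu,1)$. Its density has second moment at most $\exp(R^2\ell h^{2\alpha})$, so $\chi^2(\cN(\mu,1)\|\nu)\lesssim\ell h^{2\alpha}$. For $i>m-q$ this divergence is $e^{\mu^2}-1\lesssim\ell\gamma_i^2$. Again \eqref{tri} gives \eqref{di}.

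Summing \eqref{di} and using \eqref{orders}, we find
\[
d\lesssim N(qh)^{2\alpha}+\frac{qm}{Nu_*}+\frac{q\log m}{\ell}+\frac{q^2h}{u_*}\lesssim q^2N^{e(\alpha)}.
\]
Thus $d\le N^e$ for small $\iota$. Parts (i) and (ii) follow from Lemmas \ref{replace} and \ref{pilot}. In part (iii) we have $\sQ(\Omega_*)=1$, because $\gamma_i\ge N^{-\alpha/(2\alpha+1)}$. Hence $\sP(\Omega_*)=1$, and Lemma \ref{replace} applies again. \qed

\subsection{Proof of Proposition \ref{P2}}
\subsubsection*{Preliminaries: the extremal problem}
We regard $\HH$ as a closed subspace of the real Hilbert space of transforms of real $L^2$ functions. Its orthogonal complement is $\{\bar a:a\in\HH\}$. By the theorem of F.~and M.~Riesz, a nonzero element of $\HH$ is nonzero almost everywhere. For $a,\beta\in\HH$ put
\[
\Phi(a)=\|a\|^2+\frac1{2\pi}\int(1-|z+\bar a|^2)_+,\qquad \Psi(\beta)=\|(1-|z+\beta|)_+\|^2-\|\beta\|^2.
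\]
Both functionals are continuous. For $\Phi$, note that the integrand is Lipschitz in $a$ and vanishes outside $\{|z|\le2\}\cup\{|a|\ge1\}$.

\begin{lemma}[Duality]\label{dual}
The minimum in \eqref{kappa} is attained, and $\max\Psi=\kappa_s>\kappa_s^0$. If $a,\beta\in\HH$ satisfy
\begin{equation}\label{foc}
z+\bar a=\frac{z+\beta}{\min(1,|z+\beta|)},
\end{equation}
then $a$ is a minimiser and $\beta$ maximises $\Psi$.
\end{lemma}
\begin{proof}
If $|z+\bar a|\ge1$, then $(1-|z+\beta|)_+\le|\bar a-\beta|$. Hence
\[
\Psi(\beta)\le\|\bar a-\beta\|^2-\|\beta\|^2=\|a\|^2,
\]
with equality under \eqref{foc}. It remains to find a solution of \eqref{foc}.

The function $t\mapsto(1-t)_+^2-t^2$ is concave and decreasing on $[0,\infty)$. The integrand of $\Psi$ is this function of $|z+\beta|$ plus an affine function of $\beta$, so $\Psi$ is concave. From $(1-|z+\beta|)_+\le1_{\{|z|\le3\}}+|\beta|/2$ we see that $\Psi(\beta)\to-\infty$ as $\|\beta\|\to\infty$. So a maximiser $\beta$ exists. We have $z+\beta\ne0$ a.e., because $(z+\beta)(1+i\omega)^{-s-1}$ is a nonzero element of $\HH$.

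Let $D$ be the right side of \eqref{foc}. Then $D-z\in L^2$. By dominated convergence, the derivative of $\Psi$ at $\beta$ in a direction $\beta'\in\HH$ is $-2\langle D-z,\beta'\rangle$. It vanishes for all $\beta'$, so $D-z=\bar a$ for some $a\in\HH$.

Finally, the constraint in \eqref{kappa} implies $|a|\ge(1-|z|)_+$. Equality a.e.\ would make $a$ a nonzero element of $\HH$ that vanishes for $|\omega|>1$, which is impossible. Hence $\kappa_s>\kappa_s^0$.
\end{proof}

For $\beta\in\HH$ and a function $\mathsf S\ge0$, put $\mathsf m=|1+\beta/z|$ and
\[
\mathcal R=\frac1{2\pi}\int\frac{\mathsf S}{\mathsf S+\mathsf m^2},\qquad \mathcal C=\|\beta\|^2+\frac1{2\pi}\int|z|^2\mathsf S.
\]
Pointwise maximisation over $\mathsf S$ gives
\begin{equation}\label{RC}
\mathcal R-\mathcal C\le\Psi(\beta),\quad\text{with equality for }\ \mathsf S=\mathsf m\,(1/|z|-\mathsf m)_+ .
\end{equation}
In the case of equality, $\mathcal R=(2\pi)^{-1}\int(1-|z+\beta|)_+$.

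\begin{lemma}\label{sone}
We have $\kappa_1=4\sin^3\vartheta/(9\pi)$.
\end{lemma}
\begin{proof}
Let $I=\cos\vartheta$ and, for $\operatorname{Re}p>0$,
\[
g(p)=-\frac1{2\pi}\int_{-\sin\vartheta}^{\sin\vartheta}\frac{\log(u^2+I^2)}{p-iu}\,du.
\]
This function is bounded and analytic, and $\operatorname{Re}g(i\omega)=\frac12\log_+(1/(\omega^2+I^2))$. The equation for $\vartheta$ gives $g(p)=I/p+O(p^{-3})$ at infinity. Therefore $\beta=(p+I)e^{-g}-p$ and $a=(I-p)e^g+p$, evaluated at $p=i\omega$, belong to $\HH$. They satisfy
\[
(z+\beta)(\bar z+a)=\omega^2+I^2,\qquad |z+\bar a|^2=\max(1,\omega^2+I^2),
\]
which gives \eqref{foc}. The corresponding value of $\mathcal R$ is $(2\pi)^{-1}\int(\sin^2\vartheta-\omega^2)_+=2\sin^3\vartheta/(3\pi)$.

Dilating $\beta/z$ and $\mathsf S$ by a factor $\lambda$ turns $\mathcal R-\mathcal C$ into $\lambda\mathcal R-\lambda^3\mathcal C$. This is maximal at $\lambda=1$, so $\mathcal R=3\mathcal C$ and $\kappa_1=2\mathcal R/3$.
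\end{proof}

\begin{lemma}\label{dense}
For $\gamma>0$, the functions $(i\omega)^\gamma\hat\phi$ with $\phi\in C_c^\infty(0,\infty)$ are dense in $\HH$.
\end{lemma}
\begin{proof}
They belong to $\HH$ by the Paley--Wiener theorem. For $\eta>0$, the function $(\eta+i\omega)^{-\gamma}\hat\phi$ is the transform of the convolution of $\phi$ with a gamma kernel. This is a Schwartz function supported in $(0,\infty)$. Cutting it off smoothly shows that $(i\omega/(\eta+i\omega))^\gamma\hat\phi$ lies in the closure of our set. Let $\eta\to0$.
\end{proof}

Below, $w[k]=\int_0^1e^{-2\pi ikt}dB_t$. A subscript $k$ on a function of $\omega$ means evaluation at $2\pi kb$, and $\phi_b=b^{-1}\phi(\cdot/b)$. We always have $1/b\asymp N^{1/(2s+1)}$. We use repeatedly that a weighted sum of independent $\chi^2$ variables, with bounded weights summing to $O(1/b)$, deviates from its mean by $\delta/b$ with probability at most $e^{-c/b}$.

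\subsubsection*{The upper bound}
Fix $\delta>0$ and an integer $r>s$. By Lemmas \ref{dual} and \ref{dense} there is $a=(i\omega)^{r-s}\hat\phi$, with $\phi\in C_c^\infty(0,T)$ for some $T$, such that $\Phi(a)\le\kappa_s+\delta$. Then $za=\hat\psi$ with $\psi=\phi^{(r)}$.

For complex $f,w$ and $y=f+w$ we have
\begin{equation}\label{point}
|\Gamma y-f|^2\le|zf-\bar aw|^2+(1-|D|^2)_+|w|^2.
\end{equation}
Indeed, $\Gamma y-f=w-(1-\Gamma)y$ and $zf-\bar aw=zy-Dw$. If $|D|\le1$, the right side equals $|w-\bar Dzy|^2+(1-|D|^2)|zy|^2$. If $|D|>1$, it equals $|D|^2|w-zy/D|^2$.

Apply \eqref{point} to $f[k]$ and $\eps w[k]$, and sum over $k$. On $\{f\in\cW^s\}$ this gives
\[
\|\hat f-f\|_2^2\le L^2b^{2s}+\eps^2\sum_k\big(|a_k|^2+(1-|D_k|^2)_+\big)|w[k]|^2-2\eps\int_0^1g\,dB.
\]
Here $g$ is the periodic convolution of $f$ with $\psi_b$. It is smooth, and the last integral is defined by parts. On $\{f\in\cW^s\}$ we have $\|g\|_2+b\|g'\|_2\lesssim b^s$, because $a$ and $\omega a$ are bounded.

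The weights in the sum add up to $(\Phi(a)+o(1))/b$. So the second term is at most $(\kappa_s+2\delta)\eps^2/b$, except with probability $e^{-c/b}$.

On $[Tb,1]$ the process $g$ is adapted, because $\psi$ is causal, and the integral is an It\^o integral. The exponential martingale inequality gives
\[
Q\Big[\eps\Big|\int_{Tb}^1g\,dB\Big|>\delta b^{2s},\ f\in\cW^s\Big]\le2\exp(-cb^{2s}/\eps^2)\le2e^{-c'/b}.
\]
On $[0,Tb]$, integration by parts bounds the integral by
\[
C\big(b^{-1/2}\|g\|_2+b^{1/2}\|g'\|_2\big)\sup_{[0,Tb]}|B|\lesssim b^{s-1/2}\sup_{[0,Tb]}|B|,
\]
which has the same tail. Since $L^2b^{2s}+\kappa_s\eps^2/b=C_s\eps^{4s/(2s+1)}$ and $\delta$ is arbitrary, part (i) follows.

\subsubsection*{The lower bound}
Fix $\delta>0$ and an integer $r\ge s+3$. By Lemmas \ref{dual} and \ref{dense} there is $\beta=z\hat\phi$, with $\phi\in C_c^\infty(0,T)$, such that $\Psi(\beta)>\kappa_s-\delta$. Here $\mathsf m=|1+\hat\phi|$. Put
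\[
\mathsf S=\mathsf m\big((|z|+\eta)^{-1}-\mathsf m\big)_++\eta(1+\omega^2)^{-r}.
\]
The first term is continuous with compact support. By \eqref{RC} and monotone convergence, we can fix $\eta>0$ with $\mathcal R-\mathcal C\ge\kappa_s-\delta$. Now take $b^{2s+1}=(1+\delta)\mathcal C\eps^2/L^2$.

\emph{A periodic model.} Let $V$ be independent of $B$, with $V[k]=\eps\sqrt{\mathsf S_k}\,w'[k]$, where $w'$ is a copy of $w$. Under a law $Q^\circ$, let
\[
f=1+V+\eps\int_0^1\phi_b^{\rm per}(\cdot-u)\,dB_u,\qquad dY=f\,dt+\eps\,dB,
\]
where $\phi_b^{\rm per}$ is the periodisation of $\phi_b$. Given $Y$, the coefficients $f[k]$, $k\ge0$, are independent Gaussian variables with variances $\eps^2\mathsf S_k/(\mathsf S_k+\mathsf m_k^2)$. Moreover $\sum_k|2\pi k|^{2s}|f[k]|^2$ has mean $(1+o(1))L^2/(1+\delta)$. By Anderson's lemma and the $\chi^2$ bound, for every randomised estimator the event
\[
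E=\big\{\|\hat f-f\|_2^2\le(1-\delta)\mathcal R\eps^2/b\big\}\cup\{f\notin\cW^s\}
\]
satisfies $Q^\circ(E)\le2e^{-c/b}$. The inequality of arithmetic and geometric means gives
\[
\mathcal R\ge\mathcal C+\kappa_s-\delta\ge(2s+1)\,\mathcal C^{1/(2s+1)}\Big(\frac{\kappa_s-\delta}{2s}\Big)^{2s/(2s+1)}.
\]
So, for small $\delta$, the threshold in $E$ exceeds $x\eps^{4s/(2s+1)}$.

\emph{An adapted and bounded version.} Cut $[0,1]$ into blocks of length $b$, the last possibly shorter. Let $M_j$ be $b^{-1/2}$ times the largest deviation of $B$ on block $j$ from its value at the start of the block. Let $H_u=1$ if $u\le1-Tb$ and this normalised deviation has not yet reached $\log(1/b)$ in the current block. Let $H_u=0$ otherwise. Define $Q^1$ like $Q^\circ$, with $H_u\,dB_u$ in place of $dB_u$ in the formula for $f$. No term now wraps around the interval. Taking $V$ to be $\cF_0$-measurable, we get $Q^1\in\cG_n$.

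The two versions of $f$ differ by $F=\eps\int\phi_b^{\rm per}(\cdot-u)(1-H_u)dB_u$. Given $B$, this is a shift of $V$. Its squared Cameron--Martin norm is
\[
\|F\|_V^2=\eps^{-2}\sum_k\frac{|F[k]|^2}{\mathsf S_k}\lesssim\eps^{-2}\big(\|F\|_2^2+b^{2r}\|F^{(r)}\|_2^2\big)\lesssim\sum_j\zeta_j.
\]
Here $\zeta_j=M_j^2$ if $M_j\ge\log(1/b)$ or block $j$ meets $[1-Tb,1]$, and $\zeta_j=0$ otherwise. The last bound holds because block $j$ contributes to $F$ only on an arc of length $(T+1)b$, and, by parts, the $i$th derivative of its contribution is $O(\eps b^{-1/2-i}\sqrt{\zeta_j})$.

The $\zeta_j$ are independent. For a small fixed $\lambda>0$, $\E e^{\lambda\zeta_j}$ is bounded, and it tends to $1$ uniformly over all but $T+2$ blocks. Hence, for some $p>1$, the density of $Q^1$ with respect to $Q^\circ$ has $p$th moment at most
\[
\E\exp\big(\tfrac12p(p-1)\|F\|_V^2\big)=e^{o(1/b)}.
\]
H\"older's inequality gives $Q^1(E)\le e^{-c'/b}$.

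By the choice of $H$, the feedback term $F^1=f-1-V$ always satisfies
\[
\|F^1\|_\infty+b\|(F^1)'\|_\infty\lesssim b^s\log(1/b).
\]
The process $V$ satisfies the same bound with probability tending to one, since it is stationary Gaussian with $\E|V^{(i)}_t|^2\lesssim b^{2s-2i}$ for $i\le2$. Let $Q$ be $Q^1$ conditioned on this $\cF_0$-measurable event. Then $Q\in\cG_n$ and $Q(E)\le2Q^1(E)$. Since $\alpha<s$, condition \eqref{local} holds. \qed

\subsection{Proof of Proposition \ref{P3}}
We use Whitney's inequality \cite{DL}. If $f\in\cB^t$ with $t<r$, and the intervals $I$ are disjoint and have the same length $u$, then
\begin{equation}\label{whit}
\sum_I\min_{\deg\pi<r}\|f-\pi\|_{L^2(I)}^2\lesssim u^{2t}.
\end{equation}

Write $y_i=p_i+\eps w_i$, where $p_i$ is the projection of $f$ on interval $i$. The vector $w_i$ is standard normal and independent of $\cF_{(i-1)/M}$. Put
\[
r_i=p_i-Tp_{i-1},\qquad g_i=p_i-\hat p_i^{\,b},\qquad \Delta_b=\sum_{i>i_0}|g_i|^2.
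\]
All bounds below hold on $\{f\in\cB^s\}$, and $O_P$ is uniform over $\cG_n$ and simultaneous in $b$. By \eqref{whit}, $\sum|r_i|^2\lesssim M^{-2s}\asymp\eps^2$, and
\begin{equation}\label{loss}
\|\hat f_b-f\|_2^2=\Delta_b+\eps^2\sum_{i\le i_0}|w_i|^2+O(\eps^2)=\Delta_b+O_P(\rho_n^2).
\end{equation}

For $i>i_0$, the forecast $\hat p_i^{\,b}$ is known at time $(i-2)/M$. Therefore
\begin{align*}
g_i'&=Tp_{i-1}-\hat p_i^{\,b}=g_i-r_i&&\text{is known at time }(i-1)/M,\\
g_i''&=T^2p_{i-2}-\hat p_i^{\,b}=g_i-r_i-Tr_{i-1}&&\text{is known at time }(i-2)/M.
\end{align*}
Expanding the product, we obtain
\begin{align*}
\hat\Delta_b-\Delta_b={}&-\sum\langle r_i,g_i\rangle+\eps\sum\langle g_i',w_i\rangle+\eps\sum\langle g_i'',Tw_{i-1}\rangle\\
&+\eps\sum\langle r_i+Tr_{i-1},Tw_{i-1}\rangle+\eps^2\sum\langle Tw_{i-1},w_i\rangle.
\end{align*}
The first term is at most $\Delta_b/6+C\eps^2$ in absolute value. The last two do not depend on $b$ and are $O_P(\eps^2\sqrt M)$, the fourth by Cauchy--Schwarz and the fifth by orthogonality. The second and third are martingales. For predictable $a_i$ and $\lambda>0$,
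\[
Q\Big[\eps\Big|\sum\langle a_i,w_i\rangle\Big|>\frac\lambda2\sum|a_i|^2+\frac{\eps^2\sqrt M}\lambda\Big]\le2e^{-\sqrt M}.
\]
Taking $\lambda$ small and a union bound over the $O(\log M)$ values of $b$, we conclude that
\begin{equation}\label{Dhat}
|\hat\Delta_b-\Delta_b|\le\tfrac12\Delta_b+O_P(\rho_n^2).
\end{equation}
Together with \eqref{loss}, this gives \eqref{cover} for large $C_0$.

It also gives $\hat\rho^2\le3\min_b\Delta_b+O_P(\rho_n^2)$. For $f\in\cB^t$, inequality \eqref{whit} applied to unions of three consecutive blocks yields $\Delta_b\lesssim b^{2t}+O_P(\eps^2/b)$ for each $b$. If $s\le t\le2s-1/2$, we can choose $b\asymp\eps^{2/(2t+1)}$ within $[1/M,1/\sqrt M]$. This proves \eqref{size}. \qed

\subsection{Proof of Proposition \ref{P4}}
Put $u=\eps^{1/s}$ and $\nu=\theta u^{-1/2}$, so that $\eps^2\nu=\theta\rho_n^2$. Fix an integer $r>s+1$. Constants in this section do not depend on $\theta\le1$, but $o(1)$ terms may.

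We take $f=1+F$, with $F$ centred Gaussian. Suppose that $F$ is stationary with spectral density $\mathsf S$, and let $I_\gamma=\int(1+\omega^2)^\gamma\mathsf S$. We shall use three standard facts.
\begin{itemize}
\item The $L^2$ Sobolev norm of order $s$ of $F$ on a bounded interval has second moment $O(I_s)$, and it dominates the seminorm defining $\cB^s$.
\item If $I_\gamma\to0$ for some $\gamma\in(\alpha,1]$, then $1+F\in\cH^\alpha$ with probability tending to one, by Kolmogorov's criterion.
\item The variance of $\|F\|_2^2$ is $O(\int\mathsf S^2)$.
\end{itemize}

\subsubsection*{The white noise model}
Let $B$ be two-sided and $F_t=\eps\int_{-\infty}^t\phi(t-t')\,dB_{t'}$, where
\[
\hat\phi(\omega)=-\frac{2\nu}{\nu+i\omega}\,(1+iu\omega)^{-r}.
\]
This filter is causal, so the law belongs to $\cG_n$. The stationary process $(dY-dt)/\eps$ has spectral density $|1+\hat\phi|^2$. Since $|1-2\nu/(\nu+i\omega)|=1$,
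\[
\big||1+\hat\phi|^2-1\big|\lesssim\nu\min(u,1/|\omega|).
\]
The right side has $L^2$ norm $O(\nu\sqrt u)=O(\theta)$. So the covariance operator on $L^2([0,1])$ differs from the identity by $O(\theta)$ in Hilbert--Schmidt norm. By \eqref{gauss} and Pinsker's inequality, the total variation distance is $O(\theta)$.

Next, $\E F_t^2\sim2\nu\eps^2$ and $\int|\hat\phi|^4\lesssim\nu=o(\nu^2)$. Hence $\|F\|_2^2/(2\theta\rho_n^2)\to1$ in probability. For $1/2<\gamma\le s$ we have
\[
I_\gamma\lesssim\eps^2(\nu+\nu^2u^{1-2\gamma})=o(1)+\theta^2u^{2(s-\gamma)}.
\]
Taking $\gamma=s$, and then $\gamma$ strictly between $\max(\alpha,1/2)$ and $\min(s,1)$, proves the first assertion.

\subsubsection*{Independent errors: an auxiliary Gaussian system}
Let $s\ge2$. The volatility can no longer see the errors, so it must infer the noise in the score from the latent price. It does so by using more and more frequencies of $X$ as the time scale of the feedback grows.

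Take cells of exactly $k$ observations and length $h=k/n\asymp u^{7/6}$, and put $\ell=Nh$. Running the experiment to the end of the last cell and revealing $X$ at the cell ends can only increase the total variation distance. We therefore take the outer vectors as data.

Choose $2^J\asymp u^{-1/6}$ and split $\{0,\dots,k-1\}$ into bands
\[
\Lambda_0=\{l\le\ell\},\qquad \Lambda_j=\{2^{j-1}\ell<l\le2^j\ell\}\ \ (1\le j\le J),\qquad \Lambda_{J+1}=\{l>2^J\ell\}.
\]
Let $S_j$, $G_j$ and $\ell_j$ be the quantities of Section \ref{kernels} for $\Lambda_j$ and $x_0=1$. Since $\lambda_l\asymp(l/\ell)^2$, we have $\ell_j\lesssim8^{-j}\ell$. Also $\ell_*=\sum_j\ell_j\sim\ell$. Numbers $n_j\asymp2^j\ell$ will be specified later.

Let $w_{ij}$ and $w'_{ij}$, for cells $i\in\mathbb Z$, be independent standard normal variables. Define
\begin{equation}\label{ideal}
G_{ij}=\sqrt{\ell_j}F_i+w_{ij}\ \ (j\le J+1),\qquad \xi_{ij}=\sqrt{\ell_j}w_{ij}+\sqrt{n_j}w_{ij}'\ \ (j\le J),
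\end{equation}
\begin{equation}\label{feedback}
T_{ij}=\ell_*^{-1/2}\sum_{j'\le j}\xi_{ij'},\qquad \sqrt{\ell_*}\,F=V+\sum_{j\le J}\phi_jT_{\cdot j}.
\end{equation}
Here the $\phi_j$ are causal filters acting on the index $i$, and $V$ is an independent stationary Gaussian sequence. The $G_{ij}$ represent what the statistician sees and the $\xi_{ij}$ what the volatility sees.

We use frequencies $|\omega|\le\pi/h$, normalised so that white noise has spectral density $1$. Let $p=(1-e^{-ih\omega})/h$. Then $|p|\asymp|\omega|$, $|p|\le|\omega|$ and $\operatorname{Re}p=h|p|^2/2$. Define the transfer functions
\[
\phi_*=-\frac\nu{\omega_0+p},\qquad L_j=e^{-irh\omega}(1+2^jup)^{-r}\ \ (j\le J),\qquad L_{J+1}=0,
\]
\[
\phi_j=\phi_*(L_j-L_{j+1}),\qquad \phi=\sum_{j\le J}\phi_j=\phi_*L_0.
\]
Since $\operatorname{Var}T_{ij}\lesssim2^j$, the spectral density $\mathsf S_T$ of the sum in \eqref{feedback} satisfies
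\[
\mathsf S_T\lesssim\Big(\sum_j2^{j/2}|\phi_j|\Big)^2,\qquad\text{and hence}\qquad \mathsf S_T\le C_12^J|\phi_*|^2,
\]
with $C_1$ independent of $\omega_0$. Take $\omega_0=C_12^J\nu\asymp\theta u^{-2/3}$. Then $\mathsf S_T\le-2\operatorname{Re}\phi_*$, so we may give $V$ the spectral density
\[
\mathsf S_V=(-2\operatorname{Re}\phi_*-\mathsf S_T)\,1_{\{|\omega|\le\omega_1\}},\qquad \omega_1=u^{-5/6}.
\]
Write $\mathsf S=\mathsf S_T+\mathsf S_V$. We shall use the bounds
\[
0\le-\operatorname{Re}\phi_*\lesssim\frac{\nu\omega_0}{\omega_0^2+\omega^2}+\nu h,\qquad |1-L_j|\lesssim2^ju|\omega|,\qquad |L_j|\lesssim(1+2^ju|\omega|)^{-r}.
\]

\emph{The signal is hidden.} Let $\mathbf e=(\sqrt{\ell_j/\ell_*})_j$, a unit vector. The covariance of $T_{ij}$ with $w_{i\cdot}$ equals $\mathbf e$ up to $O(2^{-3j/2})$. So the spectral density matrix of $G_{i\cdot}$ differs from the identity, in Hilbert--Schmidt norm, by at most
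\[
|\mathsf S+2\operatorname{Re}\phi|+C\sum_j2^{-3j/2}|\phi_j|\ \lesssim\ |\phi-\phi_*|+|\operatorname{Re}\phi_*|1_{\{|\omega|>\omega_1\}}+\sum_j2^{-3j/2}|\phi_j|.
\]
For the terms on the right we have
\[
\int|\phi-\phi_*|^2\lesssim\theta^2,\qquad \int_{|\omega|>\omega_1}|\operatorname{Re}\phi_*|^2\lesssim\frac{\nu^2\omega_0^2}{\omega_1^3}+\nu^2h\to0,
\]
\[
\int|\phi_j|^2\lesssim2^j\theta^2\ \ (j<J),\qquad 8^{-J}\int|\phi_J|^2\lesssim\frac{8^{-J}\nu^2}{\omega_0}\to0.
\]
Therefore the covariance matrix of $(G_{ij})$ over $\lceil1/h\rceil$ consecutive cells is within $C\theta+o(1)$ of the identity in Hilbert--Schmidt norm. By \eqref{gauss}, its law is within $C\theta+o(1)$ of the standard normal law in total variation.

\emph{The signal is large and smooth.} We have $\E F_i^2\asymp\eps^2\int\mathsf S$. Since $\mathsf S\le-2\operatorname{Re}\phi_*$, with equality for $|\omega|\le\omega_1$, we get $\int\mathsf S\asymp\nu$ and $\int\mathsf S^2\lesssim\nu$. So $h\sum_{1\le i\le1/h}F_i^2\gtrsim\theta\rho_n^2$ with probability tending to one. For $\gamma\in\{1,s\}$,
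\[
\int|\omega|^{2\gamma}\mathsf S\lesssim\Big(\sum_{j\le J}2^{j/2}\nu(2^ju)^{1/2-\gamma}\Big)^2+\nu\omega_0\omega_1^{2\gamma-1}.
\]
This yields
\begin{equation}\label{smooth}
\eps^2\int|\omega|^{2s}\mathsf S\lesssim\theta^2+u^{(s-1)/3},\qquad \int\omega^2\mathsf S\lesssim J^2u^{-2}.
\end{equation}

Interpolate by $F(t)=\sum_iF_i\,\mathsf b(t/h-i)$, where $\mathsf b$ is the centred B-spline of order $r$. Because of the delay in $L_j$, both $F_i$ and the path of $F$ on cell $i$ depend only on $V$ and on the $\xi_{i'j}$ with $i'<i$. By \eqref{smooth} and Gaussian tail bounds, the events
\[
\Omega_i=\Big\{|F_i|\le\ell^{-1/2},\ \sup_{\text{cell }i}|F(t)-F_i|\le\delta_n\Big\},\qquad \delta_n=\eps\,\frac hu\log^2N,
\]
hold for all our cells simultaneously with probability tending to one. As $\delta_n=o(\rho_n)$, it follows that $\|F\|_2^2\gtrsim\theta\rho_n^2$ with probability tending to one.

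After an independent uniform shift in $[0,h]$, the process $F(t)$ is stationary. Its spectral density is of order $\eps^2\mathsf S(\omega)\,|\sin(h\omega/2)/(h\omega/2)|^{2r}$, with $\mathsf S$ extended periodically. By \eqref{smooth}, $I_s\lesssim\theta^2+o(1)$ and $I_1\to0$. So $1+F\in\cD_s$ with probability at least $1-C\theta^2-o(1)$.

\subsubsection*{Independent errors: completion of proof}
We now realise this system with a price process. Let $V$ and the $\xi_{ij}$ with $i\le0$ be $\cF_0$-measurable, with the laws above. Define $F$ by \eqref{feedback} and interpolation, and put $f=\max(1+F,1/2)$. On cell $i\ge1$, let $x=\max(1+F_i,1/2)$, and let $(\tilde y_l)$ be the outer vector computed from $X$ without errors. Set
\[
\xi_{ij}=\frac{v'(x)}{2v(x)}\sum_{l\in\Lambda_j}\Big(\frac{\tilde y_l^2}{v(x)}-1\Big)+\sqrt{2^j\ell}\;w''_{ij},
\]
with new independent standard normal variables $w''_{ij}$. The errors $\eta_j$ are never used, so this law belongs to $\cE_n^{\rm ind}$.

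Let $A_i$ consist of the outer vector $y$ of cell $i$ and of $\xi_{i\cdot}$. We compare three conditional laws for $A_i$.
\begin{itemize}
\item The \emph{true} law is the one just defined.
\item The \emph{frozen} law is obtained by setting $f=x$ on the cell.
\item Under the \emph{ideal} law, the bands of $y$ are independent with the laws $\tilde\sN_x$ of Lemma \ref{cell}, and $\xi_{ij}$ is given by \eqref{ideal} with $G_{ij}=G_j(y)$.
\end{itemize}

\emph{True and frozen laws.} The pair $A_i$ is a randomised function of $(\tilde y_l)_{l\le2^J\ell}$ and $(y_l)_{l>2^J\ell}$. By \eqref{gauss}, the relative entropy on $\Omega_i$ is $O(2^J\ell\delta_n^2)$. The sum over cells is
\[
O(2^JN\delta_n^2)=O(u^{1/6}\log^4N)\to0.
\]

\emph{Frozen and ideal laws.} Work on $\Omega_i$, where $x=1+F_i$. The bands are independent under both laws. By Lemma \ref{cell}, the two laws of $y$ differ by $O(\ell^{-1/2})$ in total variation on each band.

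Under the frozen law put $\zeta_l=y_l/\sqrt{v(x)+\lambda_l}$ and $g_l=v(x)/(v(x)+\lambda_l)$. Given $y$, the variables $\tilde y_l/\sqrt{v(x)}$ are independent with laws $\cN(\sqrt{g_l}\,\zeta_l,1-g_l)$. Hence $\E[\xi_{ij}\mid y]$ is the score of band $j$ at $x$, namely
\[
\frac{v'(x)}2\sum_{l\in\Lambda_j}\frac{\zeta_l^2-1}{v(x)+\lambda_l}.
\]
Since $\ell F_i^2\le1$, Taylor expansion shows that this differs from $S_j-\ell_jF_i$ by $O(1)$ in $L^2$. By Lemma \ref{cell} and Cauchy--Schwarz, it then differs from $\sqrt{\ell_j}(G_j-\sqrt{\ell_j}F_i)$ by $O(1)$ in $L^1$.

Define $n_j$ as the expectation of $\operatorname{Var}(\xi_{ij}\mid y)$ under the frozen law with $x=1$. Then $n_j\asymp2^j\ell$, and $\operatorname{Var}(\xi_{ij}\mid y)/n_j-1$ is $O(\ell^{-1/2})$ in $L^1$.

Given $y$, replace the $O(2^j\ell)$ summands of $\xi_{ij}$ one at a time by Gaussian variables with the same mean and variance, as in Lindeberg's method. The term $\sqrt{2^j\ell}\,w''_{ij}$ smooths bounded test functions to functions with third derivative $O((2^j\ell)^{-3/2})$. So the expected cost in total variation is $O(\ell^{-1/2})$.

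Altogether the frozen and ideal laws of $A_i$ differ by $O(J\ell^{-1/2})$ in total variation. The sum over cells is $O(Ju^{s-7/4})\to0$.

Coupling cell by cell, and then applying Lemma \ref{replace}, we find that the true and ideal laws of the whole system are within $o(1)$ in total variation. Under the ideal law, the conditional law of the outer vectors given $(G_{ij})$ is the same as for $f\equiv1$, and for $f\equiv1$ the $G_{ij}$ are independent standard normal. The properties established for the auxiliary system therefore hold for our law in $\cE_n^{\rm ind}$. \qed

\end{document}
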